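\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\bfA}{\mathbf{A}}\newcommand{\bfC}{\mathbf{C}}\newcommand{\bfE}{\mathbf{E}}
\newcommand{\bfF}{\mathbf{F}}\newcommand{\bfQ}{\mathbf{Q}}\newcommand{\bfR}{\mathbf{R}}
\newcommand{\bfT}{\mathbf{T}}\newcommand{\bfZ}{\mathbf{Z}}\newcommand{\bfa}{\mathbf{a}}
\newcommand{\Oo}{\mathcal{O}}\newcommand{\mA}{\mathcal{A}}\newcommand{\mE}{\mathcal{E}}
\newcommand{\mK}{\mathcal{K}}\newcommand{\mL}{\mathcal{L}}\newcommand{\mV}{\mathcal{V}}
\newcommand{\mW}{\mathcal{W}}\newcommand{\fN}{\mathfrak{N}}
\newcommand{\ov}{\overline}\newcommand{\Zl}{\ov{\bfZ}_\ell}
\newcommand{\mat}[4]{\left[\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right]}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\Fitt}{Fitt}\DeclareMathOperator{\Fr}{Fr}\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\GSp}{GSp}
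\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\len}{length}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\tr}{tr}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[The Bloch--Kato formula for the symmetric square]{Eisenstein congruences and the Bloch--Kato formula for the critical values of the symmetric square}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\phi$ be a cuspidal eigenform of level one and weight $k$, and let $\ell>2k$ be a prime at which $\phi$ has large residual image. We prove the $\ell$-part of the Bloch--Kato conjecture at every critical point of the symmetric square $L$-function of $\phi$: the Selmer group is finite and its length is the valuation of the normalized $L$-value. No ordinarity is assumed. Both inequalities come from the denominators of Klingen Eisenstein series. The upper bound uses tame twists over $\bfQ$, and the lower bound uses a base change to a high layer of the cyclotomic $\bfZ_2$-extension.
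\end{abstract}

\maketitle

\section{Introduction}

According to Bloch and Kato \cite{BlK}, a critical $L$-value divided by a suitable period should measure the order of a Selmer group. Since Ribet's work \cite{Ri}, congruences between automorphic forms have been the main source of lower bounds for such groups, while upper bounds have mostly come from Euler systems. The symmetric square $L$-function of an eigenform $\phi$ of level one and weight $k$ has $k/2$ critical points to the right of its centre, namely $s=j+k-1$ with $j=1,3,\dots,k-1$. At $j=1$ the Selmer group is the tangent space of a deformation ring, and the exact formula is a theorem of Diamond, Flach and Guo \cite{DFG}, who build on Hida \cite{Hi} and Wiles \cite{Wi}.

At the remaining points the results known to us are partial. Congruences with Klingen Eisenstein series were used by Urban \cite{Ur} in ordinary families, and by Dummigan \cite{Du} and Berger, Brown and Klosin \cite{BBK} in fixed weight, to construct Selmer classes under auxiliary hypotheses. Klosin \cite{Kl} treated a quadratic twist by means of Maass lifts. Brown and Klosin \cite{BrK} showed that a product of these $L$-values and their quadratic twists produces congruences for hermitian Ikeda lifts, provided that certain other $L$-values are units. They explained how this might yield a class in the Selmer group belonging to $j=3$, but a problem with the sign of complex conjugation left that conclusion open. In the other direction, the Euler system of Loeffler and Zerbes \cite{LZ} bounds Selmer groups of suitable non-trivial twists at ordinary primes. Sangiovanni Vincentelli and Skinner have announced an Euler system for the symmetric square built from Eisenstein classes on $\Sp_4$.

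In this paper we prove the exact formula at all of these points. Let $\rho_\phi:G_\bfQ\to\GL_2(\Oo)$ be the Galois representation of $\phi$, where $\Oo$ is the ring of integers of a large enough finite extension $E/\bfQ_\ell$, with uniformizer $\varpi$. Let $\Omega^\pm$ be the integral periods of $\phi$. As in \cite{BrK} we set
\[
L^{\rm alg}(j,\chi)=\frac{L(j+k-1,\Sym^2\phi\otimes\chi)}{\pi^{k+2j-1}\,\Omega^+\Omega^-}.
\]

\begin{thm}\label{main}
Let $\phi\in S_k(\SL_2(\bfZ))$ be a normalized eigenform. Let $\ell>2k$ be a prime, and assume that the image of $\ov\rho_\phi$ contains $\SL_2(\bfF_\ell)$. Let $j$ be odd with $3\le j\le k-1$. Let $\chi$ be the trivial character or, more generally, an even Dirichlet character of $2$-power conductor. Then
\[
\len_\Oo H^1_f\bigl(\bfQ,\ \ad^0\rho_\phi(1-j)\otimes\chi\otimes E/\Oo\bigr)=\val_\varpi L^{\rm alg}(j,\chi).
\]
In particular this Selmer group is finite.
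\end{thm}

Under these hypotheses the Tamagawa factors and the global $H^0$ terms are trivial, so Theorem \ref{main} is the $\varpi$-part of the Bloch--Kato conjecture (cf.\ \cite{Du}, \cite[Section 8]{BrK}). The critical points to the left of the centre correspond to those on the right under the functional equation and Flach's pairing \cite{Fl}. Together with \cite{DFG}, the theorem therefore covers every critical value. For a given $\phi$ it excludes only finitely many $\ell$, and it assumes neither ordinarity nor that any auxiliary $L$-value is a unit. The case $j=3$ is the conjecture for the motive $\ad^0\rho_\phi(3)$ discussed in \cite{BrK}. We do not treat higher level or twists by odd characters.

We now describe the proof. Over a totally real field $F$ we attach a Klingen Eisenstein series to $\phi$ and a character $\mu$. One of its Bessel periods is a quotient, whose numerator is a product of two values of standard $L$-functions twisted by $\mu$ and whose denominator is the symmetric square value twisted by $\mu^2$. We show that the Fitting ideal of the Selmer group clears the denominator of this quotient (Theorem \ref{machine}). This is applied twice.

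Over $\bfQ$ we let $\mu$ vary in a tame family. We choose the family so that the trivial zeros of the denominator account for the whole Fitting ideal, and this gives the upper bound.

The usual obstacle to a lower bound is that the numerator need not be a unit. To remove it we take $\mu$ of conductor $2^s$ and pass to the field $F$ cut out by $\mu^2$. The denominator is then a product over all characters of $\Gal(F/\bfQ)$, including the trivial one, whereas the numerator involves only characters of conductor exactly $2^s$. For suitable $s$ these all give units. So the sum of the lengths is at least the sum of the valuations, and each upper bound must be an equality.

Several ingredients have precedents. Ribet's method over group rings follows Wiles and Dasgupta--Kakde \cite{DK}, and Urban has used congruences to build Euler systems \cite{Ur2}. Tame families occur in Wake's work \cite{Wa} and in the OpenAI preprint on the Birch--Swinnerton-Dyer formula described in \cite{Xi}. Our auxiliary primes are chosen as in Mazur--Rubin \cite{MR}, and the count of trivial zeros uses a device of Darmon \cite{Da}. In weight two, a stronger form of the non-vanishing result of section \ref{secnv} was proved by He and Yan \cite{HY} by a different argument.

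\section{Notation and terminology}

We keep the hypotheses of Theorem \ref{main} throughout, and fix an isomorphism $\ov\bfQ_\ell\cong\bfC$. The words \emph{integral} and \emph{unit} refer to $\Zl$. We may enlarge $\Oo$ at will. We write $\bfF$ for its residue field, $\val$ for $\val_\varpi$, $\epsilon$ for the cyclotomic character (of Hodge--Tate weight $1$), and $e(z)=e^{2\pi iz}$. Frobenius elements are arithmetic. Put
\[
\kappa=j+1,\qquad n=k-\kappa,\qquad m=(j+k-1)/2 .
\]
Thus $\kappa\ge4$ and $n\ge0$ are even, and $(k+1)/2<m\le k-1$. A superscript on an $L$-function indicates omitted Euler factors. The values of the $L$-functions of $\phi$ and $\Sym^2\phi$ that we use lie in the region of absolute convergence, so they are non-zero.

\subsection{Modular symbols and periods}
Let $\GL_2$ act on homogeneous polynomials $P(X,Y)$ of degree $k-2$ by $(gP)(v)=P(g^{-1}v)$. A modular symbol $D$ assigns to cusps $x,y$ a linear form $D\{x,y\}$ on these polynomials, additively in paths. We set $(D|g)\{x,y\}(P)=D\{gx,gy\}(gP)$. The periods are defined by writing
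\[
\int_x^y\phi(z)P(z,1)\,dz=(\Omega^+\Phi^++\Omega^-\Phi^-)\{x,y\}(P),
\]
where the $\Phi^\pm$ are $\Oo$-valued eigenvectors of $\diag(-1,1)$ which are non-zero mod $\varpi$. We label the signs so that the function
\[
\lambda^\pm(x)=\Phi^\pm\{x,\infty\}\bigl((X-xY)^{m-1}Y^{k-1-m}\bigr)
\]
satisfies $\lambda^\pm(-x)=\pm\lambda^\pm(x)$. For a function $h$ on $\bfZ/M\bfZ$ define $\hat h$ by $h(a)=\sum_u\hat h(u)e(au/M)$. If $\mu$ is a character mod $M$ with $\mu(-1)=\pm1$, then
\begin{equation}\label{birch}
\Lambda^M(\mu):=\frac{L^M(m,\phi\otimes\mu)}{\pi^m\Omega^\pm}=\frac{(-2i)^m}{(m-1)!}\sum_{u\bmod M}\hat\mu(u)\lambda^\pm(u/M).
\end{equation}

Let $\langle\ ,\ \rangle$ be the Petersson product on $\SL_2(\bfZ)$, not divided by the volume. Since $\ell>k$ and $\ov\rho_\phi$ is irreducible, $\langle\phi,\phi\rangle/\Omega^+\Omega^-$ generates the congruence ideal of $\phi$ in the Hecke algebra (Hida's formula \cite{Hi} together with multiplicity one \cite{FJ}). Consequently
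\begin{equation}\label{hida}
\langle G,\phi\rangle/\Omega^+\Omega^-\in\Zl\quad\text{for every $G\in M_k(\SL_2(\bfZ))$ with integral coefficients.}
\end{equation}
If $G$ is not cuspidal, one first applies an operator $T_p-1-p^{k-1}$ which acts on $\phi$ by a unit.

\subsection{Selmer groups}\label{secsel}
From now on $F$ is one of the fields $\bfQ(\zeta_{2^a})^+$ with $a\ge2$, and $K=F(i)$. Let $d=[F:\bfQ]$, let $\bfa$ be the set of embeddings of $F$, let $v_2$ be the place above $2$, and let $\chi_K$ be the character of $K/F$. The class number of $K$ is odd by Weber's theorem.

Let $R$ be the group ring over $\Oo$ of a cyclic $\ell$-group, possibly trivial, and put $\ov R=R\otimes_\Oo\Zl$. Write $A=\ad^0\rho_\phi$. Its reduction $\ov A$ is absolutely irreducible on $G_F$. For a finite order character $\chi:G_F\to R^\times$ unramified above $\ell$, put
\[
V_\chi=A(1-j)\otimes R[1/\ell](\chi),\qquad W_\chi=A(1-j)\otimes(R[1/\ell]/R)(\chi).
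\]
Let $H^1_f(F_v,W_\chi)$ be the image of $H^1_f(F_v,V_\chi)$. If $v\nmid\ell$ and $\chi$ is unramified at $v$, this is the group of unramified classes, and
\begin{equation}\label{sing}
H^1(F_v,W_\chi)/H^1_f(F_v,W_\chi)\cong W_\chi(-1)^{\Frob_v}.
\end{equation}
The Pontryagin dual of \eqref{sing} has Fitting ideal generated by the Euler factor
\[
P_v(\chi)=\det\bigl(1-\chi(\Frob_v)q_v^{-j}\Frob_v\mid A\bigr).
\]
If $\chi$ is ramified at $v_2$, then so is its reduction, and the local cohomology there vanishes. In that case we put $P_{v_2}(\chi)=1$.

For a finite set $\Sigma$ of finite places not above $\ell$, let $H^1_\Sigma(F,W_\chi)$ consist of the classes lying in $H^1_f(F_v,W_\chi)$ for all finite $v\notin\Sigma$. Let $X_\Sigma(F,\chi)$ be its Pontryagin dual. Thus $H^1_\emptyset=H^1_f$.

The Hodge--Tate weights of $V_\chi$ are $k-j$, $1-j$ and $2-k-j$. They span an interval which contains $0$ and has length $2k-2\le\ell-2$. Fontaine--Laffaille theory therefore gives the following description (\cite[Lemma 4.5]{BlK}, \cite[Section 2.1]{DFG}).

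\medskip\noindent\textbf{(FL)} Let $v\mid\ell$ and let $W'\subset W_\chi$ be a finite submodule. A class in $H^1(F_v,W')$ maps into $H^1_f(F_v,W_\chi)$ if and only if the corresponding extension of $\bfZ/\ell^a\bfZ$ by $W'$, for large $a$, is a subquotient of a lattice in a crystalline representation with weights in $[2-k-j,k-j]$.

\section{Arithmetic properties of $L$-values}

\subsection{Integrality}
Let $\ell\nmid M$. We call a function of the characters $\chi$ mod $M$ of a given parity \emph{integral} if it has the form $\sum_ax_a\chi(a)$ with $x_a\in\Zl$. By \eqref{birch}, the function $\Lambda^M$ is integral.

\begin{prop}\label{integral}
The function $\chi\mapsto L^{{\rm alg},M}(j,\chi)$ on even characters mod $M$ is integral.
\end{prop}

\begin{proof}
We use the Rankin--Selberg integral of Shimura and Zagier. We write it with Jacobi forms in order to retain the Euler factor at $2$. Let $M'=M$ if $M$ is odd and $M'=2M$ otherwise, and put $N=M'^2$. Let $\vartheta=\sum_{x\in\bfZ}e(x^2\tau+2xz)$. With the slash operator of weight $\kappa$ and index $1$, set
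\[
J_\chi=c_\chi\sum_{\gamma\in\Gamma_\infty\backslash\Gamma_0(N)}\chi(d_\gamma)\,\vartheta|\gamma,\qquad c_\chi=\pi^{-2j}L^M(2j,\chi^2).
\]

\emph{Step 1: the Fourier coefficients of $J_\chi|\mat0{-1}10$ are integral functions of $\chi$.} This form is a sum over coprime pairs $\pm(c,d)$ with $N\mid d$, weighted by $\chi(c)$. A term with $c=0$ occurs only if $M=1$, and it is integral because $2j<\ell-1$. We apply Poisson summation to the other terms as in \cite[Section 2]{EZ}. Let $t\in N^{-1}\bfZ$, $r\in\bfZ$ and $D=N(r^2-4t)$. The coefficient of $e(t\tau+rz)$ vanishes if $D\ge0$. For $D<0$ it is, up to a unit independent of $\chi$,
\[
c_\chi\pi^j|D|^{j-1/2}\sum_{c\ge1}\frac{\chi(c)}{c^{j+1}}\sum_{\substack{x,y\bmod c\\(y,c)=1}}e\Bigl(\frac{y(x^2-M'rx+Nt)}c\Bigr).
\]
This is the twist by $\chi$ of the Dirichlet series evaluated in [loc.\,cit.]. Write $D=D_0f^2$ with $D_0$ fundamental, and let $\mu_0$ be the M\"obius function. The expression equals
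\[
\pi^{-j}|D_0|^{j-1/2}L^M(j,\chi\chi_{D_0})\cdot f^{2j-1}\sum_{ab\mid f}\mu_0(a)\chi_{D_0}(a)\chi(ab^2)a^{-j}b^{1-2j}.
\]
The second factor is integral. For the first, it suffices to prove that $\pi^{-j}|D_0|^{j-1/2}\sum_{x\ne0}h(x)x^{-j}$ is integral, where $h$ is the product of $\chi_{D_0}$ and the indicator function of a class mod $M$. We expand $h$ in additive characters and use
\[
\sum_{x\neq0}e(xy)x^{-j}=-(2\pi i)^jB_j(\{y\})/j!.
\]
This settles the case $\ell\nmid D_0$. If $\ell\mid D_0$, the expansion of the Legendre symbol contributes a factor $\ell^{-1/2}$. We are left with sums $\ell^{j-1}\sum_{u\bmod\ell}(\frac u\ell)B_j(\{u/\ell+y\})$, where $y\in\bfZ_{(\ell)}$. Modulo $\bfZ_{(\ell)}$ such a sum equals $\ell^{-1}\sum_u(\frac u\ell)u^j$, which is an integer because $0<j<(\ell-1)/2$.

\emph{Step 2: the same holds for $J_\chi$.} Write $J_\chi=\sum\chi(a)J_a$, with $a\in(\bfZ/M\bfZ)^\times/\pm1$. For $y\in\bfZ_{(\ell)}$ the function $J_a(\tau,y)$ is a modular form of level prime to $\ell$. By Step 1 its expansion at $0$ is integral, so its expansion at $\infty$ is integral by the $q$-expansion principle. Fourier inversion in $y$ shows that $J_a$ has integral coefficients.

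\emph{Step 3: the integral.} Let $h$ be the function on $\bfZ/M'\bfZ$ with $h(2x)=\chi(x)$ which vanishes off the multiples of $2$. Put $(\mathcal RJ)(\tau,z)=\sum_u\hat h(u)J(\tau,z+u/M')$. This operator multiplies the coefficient of $e(t\tau+rz)$ by $h(r)$. If $J$ obeys the elliptic transformation law and $\gamma\in\Gamma_0(N)$, then $(\mathcal RJ)|\gamma=\chi(d_\gamma)\mathcal R(J|\gamma)$.

Let $\mathcal D$ be the differential operator which sends $e(t\tau+rz)$ to $e(t\tau)$ times the coefficient of $X^n$ in $(1-rX+tX^2)^{-j}$. It intertwines the slash operators of weights $\kappa$ and $k$ \cite[Section 3]{EZ}. Hence the trace of $\mathcal{DR}J_\chi$ from $\Gamma_0(N)$ to $\SL_2(\bfZ)$ is
\[
G_\chi=c_\chi\binom{k+j-2}{n}\sum_{\gamma\in\Gamma_\infty\backslash\SL_2(\bfZ)}\Bigl(\sum_{x\in\bfZ}\chi(x)x^ne(x^2\tau)\Bigr)\Big|_k\gamma .
\]
By Step 2 and the $q$-expansion principle, its coefficients are integral functions of $\chi$. Unfolding shows that $\langle G_\chi,\phi\rangle$ is a fixed unit times
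\[
\pi^{1-k}c_\chi\sum_{x\ge1}\chi(x)a_\phi(x^2)x^{1-k-j}=\Omega^+\Omega^-L^{{\rm alg},M}(j,\chi).
\]
The proposition now follows from \eqref{hida}.
\end{proof}

\subsection{Non-vanishing mod $\ell$}\label{secnv}

\begin{prop}\label{nonvan}
There are arbitrarily large $s$ such that $\Lambda^{2^s}(\mu)$ is a unit for every primitive character $\mu$ mod $2^s$.
\end{prop}

Assume that $\sqrt{-1}\in\bfF$, and let $2^e$ be the exact power of $2$ dividing $\#\bfF^\times$. Fix a sign, and write $\Phi$ and $\lambda$ for the reductions of $\Phi^\pm$ and $\lambda^\pm$. Let $\mathcal M$ be the $\bfF$-span of the translates of $\Phi$ under $\GL_2^+(\bfZ[1/2])$. Put $U(x)=\mat1x01$.

\begin{lemma}\label{detect}
Let $D\in\mathcal M$, let $P\ne0$ and let $x$ be a cusp. Suppose that, for some $a$, we have $D\{\gamma x,x\}(P)=0$ for all $\gamma\in\Gamma(2^a\ell)$. Then $D=0$.
\end{lemma}

\begin{proof}
Increase $a$ so that $D$ is $\Gamma(2^a)$-invariant and $T_pD=a_\phi(p)D$ for all primes $p\equiv1\pmod{2^a\ell}$. On $\Gamma(2^a\ell)$ the map $\gamma\mapsto D\{\gamma x,x\}$ is a homomorphism. It is independent of $x$ and equivariant for conjugation by $\Gamma(2^a)$. The polynomials killed by its image thus form a non-zero $\SL_2(\bfF_\ell)$-stable subspace. As $k-2<\ell$, this is the whole space.

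So $D\{x,y\}$ depends only on the images of $x$ and $y$ in $X(2^a\ell)$. It follows that $T_pD=(1+p)D=2D$ for the primes $p$ above. Since $\SL_2(\bfF_\ell)$ is perfect, one of these primes has $a_\phi(p)\not\equiv2$. Hence $D=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{nonvan}]
We first note that $\Phi|U(1/2)\ne\Phi$. Otherwise $\Phi$ would be invariant under $\SL_2(\bfZ[1/2])$. On the level $\ell$ subgroup of that group, $\gamma\mapsto\Phi\{\gamma\infty,\infty\}$ would then be a homomorphism killing all unipotent elements. These generate the subgroup \cite{Me}, contradicting Lemma \ref{detect}.

Fix a primitive $2^e$-th root of unity $\zeta\in\bfF$. For odd $a_0$ put
\[
\Psi=\sum_{b\bmod 2^e}\zeta^b\,\Phi|U(a_0b/2^e).
\]
This symbol is $\Gamma(4^e)$-invariant, and $\Psi|U(1/2)=-\Psi$. Its sum over all odd $a_0$ mod $2^e$ is $2^{e-1}(\Phi-\Phi|U(1/2))$. We may therefore fix $a_0$ with $\Psi\ne0$.

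Let $s\ge2e+2$. Suppose that $\sum_a\mu(a)\lambda(a/2^s)=0$ in $\ov\bfF$, where $\mu$ is primitive mod $2^s$, has the chosen sign, and satisfies $\mu(1+2^{s-e})=\zeta$. Following Washington \cite{Was}, we divide by $\mu(a)$ and take the trace from $\bfF(\mu)$ to $\bfF$. Roots of unity of $2$-power order outside $\bfF$ have trace zero, and $\mu(x)\in\bfF$ exactly when $x\equiv\pm1\pmod{2^{s-e}}$. We obtain $\sum_b\zeta^b\lambda(a/2^s+ab/2^e)=0$ for all odd $a$. In particular
\begin{equation}\label{bad}
\Psi\{a/2^s,\infty\}\bigl((2^sX-aY)^{m-1}Y^{k-1-m}\bigr)=0\quad\text{for all }a\equiv a_0\pmod{2^e}.
\end{equation}
We claim that every arithmetic progression contains a subprogression of values of $s$ for which \eqref{bad} is false. Applying the claim in turn to both signs and to every $\zeta$ proves the proposition, by \eqref{birch}.

Put $\Psi^*=\Psi|\mat01{-1}0$, $P_0=X^{m-1}Y^{k-1-m}$ and $\beta(x)=\Psi^*\{x,\infty\}(P_0)$. The function $\beta$ on $\bfQ$ has period $4^e\ell$. Fix a coset $C$ of $\Gamma(4^e\ell)$ in $\Gamma(\ell)$ whose elements have bottom row $\equiv(1,a_0)\pmod{4^e}$. Then \eqref{bad} implies
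\begin{equation}\label{recip}
\beta(2^sa/c)=\beta(2^sb/d)\qquad\text{for all }\mat abcd\in C.
\end{equation}
Indeed, choose $\delta=\mat xy{-c}{2^sa}\in\SL_2(\bfZ)$ with $4^e\mid x$. Then $\delta\equiv\mat01{-1}0\pmod{4^e}$, so $\Psi^*=\Psi|\delta$. The matrix $\delta$ sends the column $(2^sa,c)$ to $(1,0)$. It sends $(2^sb,d)$ to $(a',2^s)$ with $a'\equiv a_0\pmod{2^e}$. Modulo $\ell$ the two original columns are multiples of the standard basis vectors, so $\delta P_0$ is a multiple of the polynomial in \eqref{bad} for $a'$. This gives \eqref{recip}.

For each matrix, both sides of \eqref{recip} are periodic in $s$. So if the claim fails, then \eqref{recip} holds for all $s$ in some progression $s_0+Li$ ($i\ge0$), where we may assume that $\ell-1$ divides $L$.

Fix $\mat abcd\in C$. By Dirichlet's theorem there are large primes
\[
p_1\equiv d\pmod{4^e\ell c},\qquad p_2\equiv-p_1\pmod{4^e\ell c(p_1-1)}.
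\]
They satisfy $\gcd(p_1-1,p_2-1)=2$. Keeping the first column and staying in $C$, we can replace $d$ by $p_1$ or by $-p_2$. Hence \eqref{recip} shows that $i\mapsto\beta(2^{s_0+Li}a/c)$ has periods $p_1-1$ and $p_2-1$, and so it has period $2$.

Lemma \ref{detect} now applies to $\Psi^*|\diag(2^{s_0+2L},1)-\Psi^*|\diag(2^{s_0},1)$. It shows that $\diag(2^{2L},1)$ fixes $\Psi^*$. Since $\Gamma(4^e)$ also fixes $\Psi^*$, so do all upper and lower unipotent matrices over $\bfZ[1/2]$, and hence so does $\SL_2(\bfZ[1/2])$. Then $\Psi=\Psi|U(1/2)=-\Psi$, a contradiction.
\end{proof}

\section{Lifting Hilbert--Siegel cusp forms}

We consider holomorphic functions $G(Z;u)$ on $d$ copies of the Siegel half-space of degree two. They are required to be homogeneous polynomials of degree $n$ in a row vector $u_v=(u_{v,1},u_{v,2})$ for each $v\in\bfa$. The action of $\Sp_4(\bfR)^\bfa$ is
\[
(G|g)(Z;u)=\prod_v\det(c_vZ_v+d_v)^{-\kappa}\cdot G\bigl(gZ;(u_v(c_vZ_v+d_v)^{-1})_v\bigr).
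\]
This is the parallel weight $(k,\kappa)$. Let $\fN$ be an ideal prime to $\ell$ and divisible by $4$, and take $\Oo$ large. Let $M(\fN)$ be the $\Oo$-module of forms $G$ on the principal congruence subgroup of level $\fN$ such that $G|\gamma$ has Fourier coefficients in $\Oo[u]$ for all $\gamma\in\Sp_4(\Oo_{F,(\ell)})$. We refer to all of these as the \emph{coefficients of $G$}. Those indexed by singular matrices are called \emph{singular}. Let $S(\fN)$ be the submodule of cusp forms. Both modules are stable under the Hecke operators away from $\fN\ell$.

We use the following facts from \cite{La}. The connected Hilbert--Siegel variety of level $\fN$ has a smooth projective toroidal compactification $X$, defined over an unramified extension of $\bfZ_\ell$, whose boundary $D$ has simple normal crossings. The Hodge bundle is a sum of bundles $\omega_v$ of rank two, for $v\in\bfa$, and
\[
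\Omega:=\Omega^1_X(\log D)=\bigoplus_v\Omega_v,\qquad\Omega_v\cong\Sym^2\omega_v.
\]
Put $\omega=\bigotimes_v\det\omega_v$. There is an effective divisor $D'$ supported on $D$ such that $\omega^a(-D')$ is ample for all large $a$. With $\mW=\omega^\kappa\otimes\bigotimes_v\Sym^n\omega_v$, the $q$-expansion principle gives $M(\fN)=H^0(X_\Oo,\mW)$ and $S(\fN)=H^0(X_\Oo,\mW(-D))$.

The vanishing theorems of Lan and Suh \cite{LS} require $\ell$ to be large compared with $d$, whereas we must let $d$ grow with $\ell$ fixed. We therefore carry out the method of \cite{DI,EV,LS} one embedding at a time. Splittings of the cotangent bundle are also exploited in \cite{Zh}, under a bound involving the rank of the coefficients.

\begin{prop}\label{vanish}
One has $H^i(X,\mW(-D))=0$ for $i>0$.
\end{prop}

\begin{proof}
It suffices to work on the geometric special fibre. Let $\Fr$ be its absolute Frobenius. Let $\mV_v$ be the $n$-th symmetric power of the $v$-part of the canonical extension of $H^1_{\rm dR}$ of the universal abelian scheme. It has a logarithmic connection with nilpotent residues. Its graded module for the Hodge filtration is a Higgs bundle $(\mE_v,\theta)$, where $\theta$ takes values in $\mE_v\otimes\Omega_v$ and $\theta^{n+1}=0$. Put
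\[
\mK_v=(\mE_v\otimes\wedge^\bullet\Omega_v,\theta),\qquad\mK=\bigotimes_v\mK_v,\qquad\mV=\bigotimes_v\mV_v.
\]
Then $\mK$ is the graded complex of the logarithmic de Rham complex $\DR(\mV)$. We claim that $\mK$ is quasi-isomorphic to $\Fr_*\DR(\mV)$.

Choose an affine cover $(U_\alpha)$ with logarithmic liftings of Frobenius mod $\ell^2$. As in \cite{DI}, these give Frobenius-linear maps $\zeta_\alpha$ from $\Omega$ to closed forms, and a cocycle $h_{\alpha\beta}:\Omega\to\Oo_X$ with $dh_{\alpha\beta}=\zeta_\beta-\zeta_\alpha$. The canonical extension of $H^1_{\rm dR}$ is a logarithmic Fontaine--Faltings module (\cite[Section II and Theorem 6.2]{Fa}, applied to the compactifications of \cite{La2}). So the divided Frobenius gives isomorphisms $\varphi_\alpha:\Fr^*\mE_v\to\mV_{v'}$ on $U_\alpha$, where $v\mapsto v'$ is a permutation of $\bfa$, such that
\[
\nabla\varphi_\alpha(x)=(\varphi_\alpha\otimes\zeta_\alpha)(\theta x)\quad(x\in\mE_v),\qquad\varphi_\beta=\varphi_\alpha\circ\exp(h_{\alpha\beta}\theta).
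\]

On the product of $U_{\alpha_0\dots\alpha_r}$ with the algebraic simplex $\Delta^r$, put $h=\sum_it_ih_{\alpha_0\alpha_i}$ and $\zeta=\zeta_{\alpha_0}+dh$, where $d$ is the total differential. Consider
\[
x\otimes\eta_1\wedge\dots\wedge\eta_i\longmapsto\int_{\Delta^r}\varphi_{\alpha_0}\bigl(\exp(h\theta)x\bigr)\,\zeta(\eta_1)\wedge\dots\wedge\zeta(\eta_i).
\]
On $\mK_v$ we have $i\le3$, so the integrand has degree at most $n+3<\ell$ in the $t$'s and $dt$'s. Hence the integral and Stokes' formula make sense in characteristic $\ell$. By the identities above, the integrand does not depend on the choice of base vertex, and its formation takes $\theta$ to the total connection. By Stokes' formula we obtain, with the usual signs, a map of complexes from $\mK_v$ to the \v Cech resolution of $\Fr_*\DR(\mV_{v'})$.

The cup product of these maps sends $\mK$ to the \v Cech resolution of $\Fr_*\DR(\mV)$. On $U_\alpha$ its $\alpha$-component is $(\bigotimes_v\varphi_\alpha)\otimes\wedge^\bullet\zeta_\alpha$. Filter $\bigotimes_v\mE_v$ by degree, so that $\theta$ vanishes on the graded pieces. On each piece this component induces the Cartier isomorphism. This proves the claim.

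If $0\le B\le(\ell-1)D$, then $\DR(\mV)\to\DR(\mV(B))$ is a quasi-isomorphism, because the residues are nilpotent \cite[Lemma 2.10]{EV}. For every line bundle $\mL$, the claim, the projection formula and the Hodge filtration now give
\[
\dim\mathbf H^i(\mK\otimes\mL)\le\dim\mathbf H^i(\mK\otimes\mL^\ell(B)).
\]
By iteration we may put $\mL^{\ell^s}(B)$ on the right, for any $0\le B\le(\ell^s-1)D$. Take $\mL=\omega^{3-\kappa}$ and $B=\ell^{s-s_0}D'$, with $s_0$ large and fixed. Since $\kappa\geq4$, the bundle $\mL^{\ell^s}(B)$ is the $\ell^{s-s_0}$-th power of a fixed anti-ample bundle. Serre's vanishing theorem and duality give $\mathbf H^i(\mK\otimes\omega^{3-\kappa})=0$ for $i<3d$.

The lowest graded piece of $\mK$ is $\bigotimes_v\Sym^n\omega_v^\vee$, placed in degree zero, and it is a direct summand. The canonical bundle is $\omega^3(-D)$, so Serre duality finishes the proof.
\end{proof}

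\begin{cor}\label{lift}
Let $G\in M(\fN)\otimes R[1/\ell]$ have all its singular coefficients in $R[u]$. Then its class modulo $M(\fN)\otimes R$ lies in $S(\fN)\otimes(R[1/\ell]/R)$.
\end{cor}

\begin{proof}
Every component of $D$ is smooth and meets the toric chart of a zero-dimensional cusp. There it corresponds to a ray of non-zero semi-definite forms, so the monomials $q^T$ with $T$ totally positive vanish on it. The class is therefore a section of $\mW(-D)\otimes(R[1/\ell]/R)$. Now use the vanishing of $H^1$.
\end{proof}

\section{Eisenstein series}

Let $\sigma$ be the cuspidal representation of $\mathrm{PGL}_2(\bfA_F)$ obtained from $\phi$ by base change. Let $\Sigma$ be a finite set of finite places which contains $v_2$ and no place above $\ell$. Let $\mu$ be an $R^\times$-valued Hecke character of finite order, trivial at infinity and unramified outside $\Sigma$. Put $\chi=\mu^2$ and $\psi=\chi^{-1}\epsilon^{j-1}$. An $L$-value twisted by $\mu$ or $\chi$ is regarded as an element of $\ov R[1/\ell]$, defined one character of $R$ at a time.

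\begin{prop}\label{eis}
For some $\fN$ supported on $\Sigma$ there is a form $\bfE\in M(\fN)\otimes\ov R[1/\ell]$ with the following properties.
\begin{enumerate}
\item It is a Hecke eigenform outside $\Sigma$ and $\ell$. Its Satake parameter at $v$ has the eigenvalues of $\Frob_v$ on $\psi\oplus A\oplus\psi^{-1}$.
\item Its singular coefficients lie in $\ov R[u]$.
\item Some $\Zl$-linear combination of coordinates of its coefficients equals
\[
\pi^{jd}\,\frac{L^\Sigma(j/2,\sigma\otimes\mu)\,L^\Sigma(j/2,\sigma\otimes\mu\chi_K)}{L^\Sigma(j,\Sym^2\sigma\otimes\chi)}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
We construct $\bfE$ for each complex specialization of $\mu$.

\emph{The sections.} Let $P\subset\GSp_4$ be the stabilizer of the line through the row $(0,0,0,1)$. For $b\in P$, let $h_b\in\GL_2$ be the submatrix in rows and columns $1$ and $3$, and put $\xi_b=\det h_b/b_{44}^2$. We induce, without normalization, the representation
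\[
\sigma_s(b)=\mu(\xi_b)|\xi_b|^{(s+1)/2}\sigma(h_b),
\]
which is trivial on the centre. For finite $v$ let $\varphi_v\in\sigma_v$ be the spherical vector, normalized and, at $v_2$, diagonally translated in the usual way, so that its Whittaker function for the standard additive character $e_v$ is $1$ at the identity. For finite $v\notin\Sigma$ let $f_v$ be the spherical section with $f_v(1)=\varphi_v$.

Put
\[
w=\begin{bmatrix}\diag(1,0)&\diag(0,-1)\\ \diag(0,1)&\diag(1,0)\end{bmatrix},\qquad N(y,z)=\begin{bmatrix}1_2&\mat0yyz\\0&1_2\end{bmatrix}.
\]
Embed $K^\times$ in $\GSp_4$ by $a+ib\mapsto\diag(g,g)$ with $g=\mat ab{-b}a$. The map $(y,z,\alpha)\mapsto PwN(y,z)\alpha$ identifies $F_v^2\times K_v^\times/F_v^\times$ with an open subset of $P\backslash\GSp_4(F_v)$. Let $C_v$ be the image of $\Oo_{K,v}^\times$ in $K_v^\times/F_v^\times$. For $v\in\Sigma$ set
\[
f_v(bwN(y,z)\alpha)=\sigma_s(b)\varphi_v\qquad(y,z\in\Oo_{F,v},\ \alpha\in C_v),
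\]
and let $f_v$ vanish elsewhere.

At a real place take the polynomial-valued section which is written classically as
\[
(\det Y/Y_{11})^{(s-j)/2}\varphi_v(Z_{11})u_1^n,\qquad Y=\mathrm{Im}\,Z.
\]
Here $\varphi_v$ is the holomorphic vector of weight $k$, with Whittaker function $e(Z_{11})$.

Let $\bfE(s)$ be the Eisenstein series of $f=\bigotimes f_v$. Since $\sigma$ is tempered, the intertwining operator in its constant term is an absolutely convergent Euler product for $\mathrm{Re}\,s>2$. So $\bfE(s)$ is regular at $s=j$. At that point the archimedean sections are holomorphic in $Z$, and hence so is $\bfE(j)$. Its restriction to $\Sp_4$ is our form $\bfE$. Property (1) is immediate from the inducing data. By strong approximation, the forms $\bfE|\gamma$ with $\gamma\in\Sp_4(\Oo_{F,(\ell)})$ are the translates of $\bfE$ by the finite ad\`eles $g$ of $\Sp_4$ with $g_\ell=1$.

\emph{Proof of (2).} Every singular index can be moved to the form $\diag(t,0)$ by $\SL_2(\Oo_{F,(\ell)})$. So it suffices to examine the constant terms of the translates along $P$. The constant term of a holomorphic form of our weight has the same central exponent as $f$, so the intertwined term vanishes. Each $f_v(g_v)$ is either zero or $\sigma_j(b_v)\varphi_v$, with $b_v$ independent of $\mu$ and $b_v=1$ above $\ell$. The constant term is thus zero or $\mu(\xi_b)u_1^n$ times a unit times a prime-to-$\ell$ translate of the normalized Hilbert eigenform. Such a translate has integral coefficients.

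\emph{Proof of (3).} We compute a Bessel period, following Bump, Friedberg and Furusawa \cite{BFF}, who generalize formulas of B\"ocherer and Mizumoto. Take the ad\`elic Fourier coefficient of $\bfE(s)$ of index $1_2$ and integrate it over $\bfA_K^\times/K^\times\bfA_F^\times$. We give volume one to each $C_v$ and to $\bfC^\times/\bfR^\times$. Call the result $\mathcal B(s)$.

Up to a power of $2$, this integral is a sum over ideal classes of $K$ modulo those of $F$, followed by an average over $\mathrm{SO}(2)^\bfa$. The average preserves integrality of polynomials. As the class number of $K$ is odd, the classes are represented by squares of id\`eles that are trivial at $\ell$, and these lie in $\Sp_4$ modulo the centre. Hence the coordinates of $e^{4\pi d}\mathcal B(j)$ are integral linear combinations, independent of $\mu$, of coordinates of coefficients of $\bfE$.

The group generated by $K^\times$ and the unipotent radical of the Siegel parabolic has two orbits on the lines in $F^4$, represented by $1$ and $w$. The first contributes nothing, because the index is non-singular. Let $\mathrm{Wh}_v(g)$ be the Whittaker functional applied to $f_v(g)$. Unfolding the second orbit gives, up to a power of the discriminant of $F$,
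\[
\mathcal B(s)=\prod_v\int_{K_v^\times/F_v^\times}\int_{F_v^2}\mathrm{Wh}_v(wN(y,z)\alpha)\,e_v(-z)\,dy\,dz\,d\alpha.
\]
For $v\in\Sigma$ the local factor is $1$ by construction. For finite $v\notin\Sigma$ it is
\[
\frac{L(s/2,\sigma_v\otimes\mu_v)L(s/2,\sigma_v\otimes\mu_v\chi_{K,v})}{L(s,\Sym^2\sigma_v\otimes\chi_v)},
\]
by \cite[Theorems 1.3--1.6 and Section 6]{BFF} for $\mathrm{SO}_5=\mathrm{PGSp}_4$.

At a real place the integral converges absolutely for $\mathrm{Re}\,s\ge j$. For $s=j$ and $\alpha=1$ the inner integral is
\[
e^{-2\pi}\iint(z+i)^{-\kappa}\,e\Bigl(-\frac{y^2}{z+i}-z\Bigr)\Bigl(u_1-\frac{u_2y}{z+i}\Bigr)^n dy\,dz.
\]
The integral in $y$ is Gaussian, and $\int(1-iz)^{-a}e(-z)\,dz=e^{-2\pi}(2\pi)^a/\Gamma(a)$. We obtain
\[
e^{-4\pi}i^{-\kappa}(2\pi)^j\sum_{a=0}^{n/2}(-1)^a\binom n{2a}\frac{\Gamma(a+\frac12)}{\Gamma(a+j+\frac12)}\,u_1^{n-2a}u_2^{2a}.
\]
The average of $u_1^{n-2a}u_2^{2a}$ over $\mathrm{SO}(2)$ is $\frac{\Gamma(a+1/2)\Gamma(n/2-a+1/2)}{\pi\,(n/2)!}(u_1^2+u_2^2)^{n/2}$. By the Chu--Vandermonde identity, the local factor is therefore
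\[
e^{-4\pi}\pi^j\cdot i^{-\kappa}2^{j-n}\binom n{n/2}\frac{(m-1)!\,\Gamma(\frac12)}{(j-1)!\,\Gamma(m+\frac12)}\cdot(u_1^2+u_2^2)^{n/2}.
\]
The middle factor is a unit, because $n<\ell$ and $2m<\ell$. This proves (3).
\end{proof}

\section{Congruence}

We keep the notation of the last section. Since $0<2(j-1)<\ell-1$, the characters $\ov\psi$ and $\ov\psi^{-1}$ are distinct and ramified above $\ell$.

\begin{lemma}\label{galois}
Let $G\in S(\fN)\otimes\ov\bfQ_\ell$ be an eigenform whose eigenvalues agree with those of $\bfE$ modulo the maximal ideal. Then there is an irreducible orthogonal representation $\rho_G:G_F\to\GL_5(\ov\bfQ_\ell)$ which is unramified outside $\Sigma$ and $\ell$ and matches the Satake parameters of $G$ there. Above $\ell$ it is crystalline with weights $0,\pm(j-1),\pm(k-1)$.
\end{lemma}

\begin{proof}
By \cite{CFK}, a cuspidal representation of $\Sp_4(\bfA_F)$ transfers to an automorphic representation of $\GL_5(\bfA_F)$. The transfer respects infinitesimal characters, and it respects Satake parameters outside any given non-empty set of finite places containing the ramified ones. Apply this to $G$ and $\Sigma$, and let $\{\Pi_i\}$ be the cuspidal support of the transfer. This multiset is self-dual. The exponents of the infinitesimal character are the distinct integers $0,\pm(j-1),\pm(k-1)$.

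Each $\Pi_i$ has a Galois representation. In degrees one and two it comes from an algebraic Hecke character or from a Hilbert modular form of regular weight. A member of degree at least three is unique, hence self-dual, and \cite[Theorem 2.1.1]{BLGGT} applies. That theorem also shows that the representation is pure, and crystalline with the expected weights. The reductions of these representations add up to $\ov\psi\oplus\ov A\oplus\ov\psi^{-1}$.

No $\Pi_i$ has degree two. Its reduction would be $\ov\psi\oplus\ov\psi^{-1}$, whereas Hilbert modular forms are totally odd.

No $\Pi_i$ has degree one. Its Galois character would be $\epsilon^a$ times a finite order character unramified above $\ell$. It reduces to $\ov\psi^{\pm1}$, so $a\ne0$, and hence $|a|\ge j-1\ge2$. But the Satake eigenvalues of a non-trivial unitary spherical representation of $\Sp_4(F_v)$ have absolute value less than $q_v^2$, because its matrix coefficients tend to zero (Howe--Moore).

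So the transfer is cuspidal, and $\rho_G$ is pure of weight zero. A one-dimensional constituent would be unramified above $\ell$, which is impossible. A two-dimensional constituent would be self-dual with residually trivial determinant, hence symplectic. This contradicts the sign theorem \cite[Corollary 1.3]{BC2}, by which every self-dual irreducible constituent of $\rho_G$ is orthogonal. Thus $\rho_G$ is irreducible, and being self-dual of odd dimension it is orthogonal.
\end{proof}

\begin{thm}\label{machine}
Let $Q=\Sigma\setminus\{v_2\}$. For every $c\in\Fitt_RX_Q(F,\chi)$ one has
\[
c\cdot\pi^{jd}\,\frac{L^\Sigma(j/2,\sigma\otimes\mu)\,L^\Sigma(j/2,\sigma\otimes\mu\chi_K)}{L^Q(j,\Sym^2\sigma\otimes\chi)}\in\ov R.
\]
\end{thm}

\begin{proof}
Fitting ideals commute with extension of scalars, so we may enlarge $\Oo$ as needed. Let
\[
J=\{x\in R: x\bfE\in M(\fN)\otimes R\}.
\]
By \eqref{sing} we have $P_{v_2}(\chi)c\in\Fitt_RX_\Sigma(F,\chi)$. In view of Proposition \ref{eis}(3), it suffices to show that $\Fitt_RX_\Sigma(F,\chi)\subset J$. We may assume that $J\ne R$.

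By Proposition \ref{eis} and Corollary \ref{lift}, the class of $\bfE$ is a Hecke eigenvector in $S(\fN)\otimes(R[1/\ell]/R)$ with annihilator $J$. It defines a surjection $\bfT\to R/J$. Here $\bfT$ is a local factor of the $R$-algebra generated by the Hecke operators outside $\Sigma$ and $\ell$ acting on $S(\fN)\otimes R$. Let $I$ be the kernel. The ring $\bfT$ is reduced, and finite flat over $\Oo$. Lemma \ref{galois} gives an orthogonal representation $\rho$ over $\bfT[1/\ell]$, absolutely irreducible on every factor, such that $\tr\rho$ takes values in $\bfT$ and
\[
\tr\rho\equiv\psi+\tr A+\psi^{-1}\pmod I.
\]

Let $\mA=\rho(\bfT[G_F])$, and let $*$ be the adjoint involution, so that $\rho(g)^*=\rho(g^{-1})$. We apply the structure theory of \cite[Theorem 1.4.4, Proposition 1.5.1, Lemma 1.8.3]{BC}. It gives orthogonal idempotents $e_+,e_0,e_-\in\mA$ with sum $1$, belonging to $\ov\psi,\ov A,\ov\psi^{-1}$, such that $e_+^*=e_-$ and
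\[
e_\pm\mA e_\pm\cong\bfT,\qquad e_0\mA e_0\cong M_3(\bfT),\qquad e_a\mA e_b\mA e_a\subset Ie_a\mA e_a\quad(a\ne b).
\]
Modulo $I$, the three diagonal blocks of $\rho$ are $\psi$, $A$ and $\psi^{-1}$.

We claim that
\begin{equation}\label{corner}
e_-\mA e_+=e_-\mA e_0\mA e_+.
\end{equation}
Let $b(g)$ be the image of $e_-\rho(g)e_+$ in the quotient of the left side by the right side, reduced modulo the maximal ideal of $\bfT$. Then $b(gh)=\ov\psi^{-1}(g)b(h)+b(g)\ov\psi(h)$, and so $b(g^{-1})=-b(g)$. On the other hand $*$ is the identity on $e_-\mA e_+$, because $e_+$ has rank one and the invariant form is symmetric. This gives $b(g^{-1})=b(g)$. Hence $b=0$, and \eqref{corner} follows from Nakayama's lemma.

Write $e_0\mA e_+=B^3$ with $B$ a finite $\bfT$-module. It is faithful, by the irreducibility of $\rho$. Thus $\Fitt_\bfT B=0$, and so $\Fitt_R(B/IB)\subset J$.

By \eqref{corner}, the $e_-$-part of $\mA e_+/I\mA e_+$ is an $\mA$-submodule. The quotient by it is an extension
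\[
0\to A\otimes B/IB\to Y\to(R/J)(\psi)\to0,
\]
generated by the image of $e_+$. Twist by $\psi^{-1}$ and push out along an $R$-linear map $\beta:B/IB\to R[1/\ell]/R$. This gives a class in $H^1(F,W_\chi)$ which is unramified outside $\Sigma$ and $\ell$. Since $\mA e_+$ is a lattice in $\rho$, the class lies in $H^1_\Sigma(F,W_\chi)$ by (FL).

Suppose that the class is zero. No subquotient of $W_\chi$ has invariants, so the pushout of $Y$ to $A\otimes\mathrm{im}\,\beta$ splits. Then $A\otimes\mathrm{im}\,\beta$ is a quotient of $Y$ killed by $e_+$, which forces $\beta=0$. Since $R[1/\ell]/R$ is the Pontryagin dual of $R$, we have obtained a surjection $X_\Sigma(F,\chi)\to B/IB$. Hence $\Fitt_RX_\Sigma(F,\chi)\subset J$.
\end{proof}

\section{Consequences for the Bloch--Kato conjecture}

\subsection{The upper bound}
Let $F=\bfQ$. Let $\chi$ be as in Theorem \ref{main}, with conductor $M_0$. Write $\chi=\mu^2$, where $\mu$ is an even character modulo $2^a$ and $a\ge2$. Put $W=W_\chi$ and $\ov W=W[\varpi]$, and set $r=\dim_\bfF H^1_f(\bfQ,W)[\varpi]$.

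We give $\ov W$ the local conditions pulled back from $W$. The difference between the dimension of the local condition and that of the local $H^0$ is $1$ at $\ell$, since exactly one Hodge--Tate weight is positive. It is $-1$ at infinity, since $\chi\epsilon^{1-j}$ is even, and it is $0$ elsewhere. By the Greenberg--Wiles formula \cite[Section 2.3]{DDT}, the Selmer group of $\ov W$ and the dual Selmer group both have dimension $r$.

Let $N\ge1$. Call a prime $p$ \emph{admissible} if $p\equiv1\pmod{2^a\ell^N}$ and $\ov\rho_\phi(\Frob_p)$ has distinct eigenvalues. For such a $p$, the space $\ov W^{\Frob_p}$ is a line and a direct summand of $\ov W$. So $H^1(\bfQ_p,\ov W)\cong\Hom(G_{\bfQ_p},\bfF)$ has dimension two. Choose a surjective character $\nu_p:G_\bfQ\to\bfZ/\ell^N\bfZ$ of conductor $p$. Let $\mL_p\subset H^1(\bfQ_p,\ov W)$ be the line spanned by its reduction $\ov\nu_p$. This line is the kernel of the cup product with $\ov\nu_p$, and it is complementary to the unramified line.

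\begin{lemma}\label{primes}
There is a set $Q$ of $r$ admissible primes, each an $\ell$-th power modulo the others, such that the Selmer group of $\ov W$ with the conditions $\mL_p$ at $p\in Q$ is zero.
\end{lemma}

\begin{proof}
Suppose that $p_1,\dots,p_i$ have been chosen and that the modified Selmer group has dimension $r-i>0$. The dual Selmer group has the same dimension. Choose non-zero classes $x$ and $x'$ in these two groups.

Let $L_0$ be generated by the roots of unity of order $2^a\ell^Np_1\cdots p_i$ and by the $\ell$-th roots of $p_1,\dots,p_i$. Put $L=L_0(\ov\rho_\phi)$. As $L_0/\bfQ$ is solvable, $\ov\rho_\phi(G_{L_0})$ contains $\SL_2(\bfF_\ell)$. By Dickson's classification and \cite[Lemma 2.48]{DDT}, we have $H^1(\Gal(L/L_0),\ov A)=0$. By inflation-restriction, $x$ and $x'$ restrict to non-zero equivariant homomorphisms on $G_L$. Their images span $\ov A$, by irreducibility.

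Choose $g_0\in G_{L_0}$ such that $\ov\rho_\phi(g_0)$ has distinct eigenvalues. The elements $g\in G_L$ with $x(gg_0)\in(g_0-1)\ov A$ lie in one coset of a subgroup of index at least $\ell$, and the same holds for $x'$. Some $g$ avoids both cosets. The Tchebotarev density theorem now gives an admissible prime $p$, split in $L_0$, at which both $x$ and $x'$ are non-zero.

If we relax the condition at $p$, every Selmer class is still orthogonal to $x'$ at $p$ by global reciprocity, and so is still unramified there. Imposing $\mL_p$ therefore cuts out the classes which vanish at $p$. Because of $x$, this lowers the dimension by one.
\end{proof}

\begin{prop}\label{upper}
One has $\len_\Oo H^1_f(\bfQ,W)\le\val L^{\rm alg}(j,\chi)$.
\end{prop}

\begin{proof}
If $r=0$, this follows from Proposition \ref{integral}. Otherwise take $N$ large and $Q$ as in Lemma \ref{primes}. Put
\[
R=\Oo[t]/((1+t)^{\ell^N}-1),\qquad\nu=\sum_{p\in Q}\nu_p,\qquad\tilde\mu=\mu\cdot(1+t)^\nu,\qquad\tilde\chi=\tilde\mu^2 .
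\]
By the choice of $Q$, the characters $\ov\nu$ and $\ov\nu_p$ agree on $G_{\bfQ_p}$ for each $p\in Q$.

\emph{Step 1: some $c\in\Fitt_RX_Q(\bfQ,\tilde\chi)$ satisfies $c\equiv t^r\pmod\varpi$.} Let $S=H^1_Q(\bfQ,W_{\tilde\chi})[\varpi]$. No subquotient of $W_{\tilde\chi}$ has invariants, so global $H^1$ commutes with taking the kernel of an ideal of $R$. By (FL), it follows that $S[t]$ is the Selmer group of $\ov W$ relaxed at $Q$. By Lemma \ref{primes} its dimension is at most $r$.

Any $x\in S[t]\cap tS$ lifts to $H^1(\bfQ,W_{\tilde\chi}[\varpi,t^2])$, so $\ov\nu\cup x=0$. Then $x$ lies in $\mL_p$ for every $p\in Q$, and so $x=0$. Since $t$ is nilpotent on $S$, we get $S=S[t]$. Hence $t^r$ lies in the Fitting ideal of $X_Q(\bfQ,\tilde\chi)/\varpi$, as required.

\emph{Step 2: trivial zeros.} For $Q'\subset Q$ let $\Delta_{Q'}=\prod_{p\in Q'}\bfZ/\ell^N\bfZ$, viewed as a quotient of $G_\bfQ$ through the $\nu_p$ and as a subgroup of $\Delta_Q$. By Proposition \ref{integral} there is an element $\Theta_{Q'}\in\Zl[\Delta_{Q'}]$ whose value at each character $\xi$ is $L^{{\rm alg},M_0Q'}(j,\chi\xi^2)$. Let $\mathfrak I$ be the ideal generated by $\ell^N$ and the augmentation ideal. We show by induction that $\Theta_{Q'}\in\mathfrak I^{\#Q'}$.

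For $Q''\subsetneq Q'$, the projection $\mathrm{pr}_{Q''}\Theta_{Q'}$ is $\Theta_{Q''}$ times the Euler factors at the primes $p\in Q'\setminus Q''$. Each of these is divisible by $1-p^{-j}[\Frob_p]^2\in\mathfrak I$. So this projection lies in $\mathfrak I^{\#Q'}$. Moreover the operator $\sum_{Q''\subset Q'}(-1)^{\#(Q'\setminus Q'')}\mathrm{pr}_{Q''}$ sends a group element $(g_p)$ to $\prod_p(g_p-1)\in\mathfrak I^{\#Q'}$. This completes the induction. In particular
\[
\theta:=L^{{\rm alg},M_0Q}(j,\tilde\chi)\in(t,\ell^N)^r\,\ov R .
\]

\emph{Step 3: comparison of coefficients.} By \eqref{birch}, the element $\theta'=\Lambda^{2^aQ}(\tilde\mu)\Lambda^{2^aQ}(\tilde\mu\chi_K)$ lies in $\ov R$. At $t=0$, the Euler factors removed at $p\in Q$ are congruent to $2-a_\phi(p)$, which is a unit. So $h=\val\theta'(0)$ is finite and independent of $N$ and $Q$.

Since $k+2j-1-2m=j$, the quotient in Theorem \ref{machine} is $\theta'/\theta$. Thus
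\[
y\theta=c\theta'\qquad\text{for some }y\in\ov R.
\]
We read this identity in the quotient $\Zl[t]/(\ell^{N-r},t^{r+1})$ of $\ov R$, and denote coefficients of powers of $t$ by subscripts. There $\theta=\theta_rt^r$. Comparing the coefficients of $t^i$ for $i<r$ gives, inductively, $\val c_i\ge N-r-(i+1)h$. Take $N>r+(r+1)h$. Since $c_r$ is a unit, the coefficient of $t^r$ in $c\theta'$ has valuation exactly $h$. It equals $y_0\theta_r$, so $\val y(0)\le h$.

Now put $t=0$ in the original identity. We have $y(0)\theta(0)\ne0$, and
\[
\val c(0)\le\val\theta(0)=\val L^{\rm alg}(j,\chi)+\sum_{p\in Q}\val P_p(\chi).
\]

\emph{Step 4: removal of $Q$.} The group $H^1_Q(\bfQ,W)$ embeds in $H^1_Q(\bfQ,W_{\tilde\chi})[t]$. It is therefore finite, of length at most $\val c(0)$. In particular $H^1_f(\bfQ,V_\chi)=0$. By the Greenberg--Wiles formula in characteristic zero, $H^1_f(\bfQ,V_\chi^\vee(1))=0$ as well. The Selmer group of the lattice $\Hom_\Oo(W,(E/\Oo)(1))$ is torsion-free, since $\ov A$ is irreducible, so it vanishes. By Poitou--Tate duality, $H^1_Q(\bfQ,W)$ then surjects onto the sum of the groups \eqref{sing} for $p\in Q$. Hence
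\[
\len H^1_Q(\bfQ,W)=\len H^1_f(\bfQ,W)+\sum_{p\in Q}\val P_p(\chi).
\]
Together with Step 3, this proves the proposition.
\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $s\ge4$ as in Proposition \ref{nonvan}, so large that the given character has conductor dividing $2^{s-1}$. Let $\mu_1$ be an even primitive character mod $2^s$, and put $F=\bfQ(\zeta_{2^{s-1}})^+$. The group $\Xi$ of characters of $\Gal(F/\bfQ)$ is generated by $\mu_1^2$. So $\mu=\mu_1\circ\mathrm N_{F/\bfQ}$ satisfies $\mu^2=1$.

Apply Theorem \ref{machine} to $F$ and $\mu$, with $R=\Oo$ and $Q=\emptyset$. Here $K=\bfQ(\zeta_{2^{s-1}})$, and the products of $\mu_1$ with the characters of $\Gal(K/\bfQ)$ are exactly the primitive characters mod $2^s$. There are $d$ of each parity. When we factor the $L$-functions over $\bfQ$, the periods and the powers of $\pi$ therefore cancel, and the quotient in Theorem \ref{machine} becomes
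\[
\prod_{\mu'\text{ primitive mod }2^s}\Lambda^{2^s}(\mu')\ \Big/\ \prod_{\chi\in\Xi}L^{\rm alg}(j,\chi).
\]
The numerator is a unit by the choice of $s$. Since $\ell\nmid d$, we have $H^1_f(F,W_1)=\bigoplus_{\chi\in\Xi}H^1_f(\bfQ,W_\chi)$, and this group is finite by Proposition \ref{upper}. Theorem \ref{machine} now gives
\[
\sum_{\chi\in\Xi}\len H^1_f(\bfQ,W_\chi)\ \ge\ \sum_{\chi\in\Xi}\val L^{\rm alg}(j,\chi).
\]
By Proposition \ref{upper}, each term on the left is at most the corresponding term on the right. So equality holds for every $\chi\in\Xi$.
\end{proof}

\section{An example}

Let $\phi$ be the normalized cusp form of weight $26$ and level one. By \cite{SD}, Theorem \ref{main} applies to every prime $\ell\ge53$ other than $657931$. As the space of cusp forms is one-dimensional, $\langle\phi,\phi\rangle/\Omega^+\Omega^-$ is a unit at these primes.

Brown and Klosin \cite[Section 9]{BrK} identified the normalized values for $j=3$ and $j=5$ numerically. The only prime factors $\geq53$ in their results are $137$ for $j=3$, and $3463$ and $6761$ for $j=5$, each to the first power. Granting these numerical values, we find that
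\[
H^1_f(\bfQ,\ad^0\rho_\phi(-2)\otimes\bfQ_{137}/\bfZ_{137})\cong\bfZ/137\bfZ,
\]
and that $H^1_f(\bfQ,\ad^0\rho_\phi(-4)\otimes\bfQ_\ell/\bfZ_\ell)$ has order exactly $\ell$ for $\ell=3463$ and $\ell=6761$.

\end{document}
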